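# A singular Frobenius theorem in arbitrary codimension, and Kupka components

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic foliation of codimension $q$ whose singular set has codimension at least $q+2$ is locally defined by $df_1\wedge\dots\wedge df_q$. No complete intersection hypothesis is made, and the bound is sharp. As a consequence, the Baum–Bott rationality conjecture holds for singular components of codimension at least $q+2$. The same method solves Lins Neto's problem on Kupka components of foliations of arbitrary codimension on $\mathbb P^n$.

## 1. Introduction

Let $\mathcal F$ be a holomorphic foliation of dimension $k\ge1$ and codimension $q\ge1$ on a complex manifold of dimension $n=k+q$. Locally, $\mathcal F$ is given by an integrable $q$-form $\omega$ whose zero set $\operatorname{Sing}\mathcal F$ has codimension at least two. This *defining form* is unique up to a unit. Integrable means that $\omega=u\,dh_1\wedge\dots\wedge dh_q$ near each point where $\omega\neq0$. We call such an $h=(h_1,\dots,h_q)$ a *distinguished submersion*.

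### 1.1. The singular Frobenius problem

Malgrange [M1] proved that if $q=1$ and $\operatorname{codim}\operatorname{Sing}\mathcal F\ge3$, then $\omega=u\,df$ with $u$ a unit. In [M2] he obtained the analogous conclusion for all $q$, still with the bound $3$, under an extra hypothesis: $\omega$ must be a product $\omega_1\wedge\dots\wedge\omega_q$ of holomorphic $1$-forms *at the singular point*.

This complete intersection hypothesis is not a formal consequence of having few singularities. For example, there is a non-integrable codimension two distribution on $\mathbb C^4$ with an isolated singularity [CL2], and it cannot be written as such a product. To my knowledge, no general singular Frobenius theorem was known without the hypothesis.

**Theorem A.** *Let $\mathcal F$ be a germ of codimension $q$ foliation on $(\mathbb C^n,0)$ with defining form $\omega$. If $\operatorname{codim}\operatorname{Sing}\mathcal F\ge q+2$, there are a holomorphic germ $f:(\mathbb C^n,0)\to(\mathbb C^q,0)$ and a unit $u$ such that*
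$$\omega=u\,df_1\wedge\dots\wedge df_q .$$
*Moreover, every holomorphic first integral of $\mathcal F$ is a holomorphic function of $f$.*

The bound is sharp. The pull-back of the radial foliation of $\mathbb C^{q+1}$ by a linear projection is singular in codimension $q+1$ and has no nonconstant holomorphic first integral. For $q\geq2$, Theorem A and [M2] are complementary. Our proof uses neither of Malgrange's theorems.

**Corollary 1.** *Every irreducible component of $\operatorname{Sing}\mathcal F$ has dimension at least $\min(k,q)-1$, and this is sharp for all $k,q$. In particular, isolated singularities occur only when $k=1$ or $q=1$.*

Cerveau and Lins Neto asked whether an isolated singularity can occur for $k=q=2$ [CL2, Problem 1]. Homogeneous $2$-forms were excluded in [CL2] and [LN, Corollary 3]. The bound $\dim\operatorname{Sing}\mathcal F\ge k-1$ for $k\le q$ was announced in 2025 by Corrêa and Suwa [CSu], using residues. The new range in Corollary 1 is $k>q\ge2$.

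The next statement extends the Kupka–Medeiros product theorem, which is the case $d\omega(0)\neq0$.

**Corollary 2.** *Let $\omega$ be a germ of integrable $q$-form such that the zero set of $d\omega$ has codimension at least $q+3$. Then $\omega=f^*\eta$ for a holomorphic germ $f:(\mathbb C^n,0)\to(\mathbb C^{q+1},0)$ and a holomorphic $q$-form $\eta$.*

Let $Z$ be a compact connected component of $\operatorname{Sing}\mathcal F$, and let $\varphi$ be a polynomial in the Chern classes, homogeneous of degree $d>q$. Baum and Bott [BB] defined a residue $\operatorname{Res}_\varphi(\mathcal F,Z)\in H_{2n-2d}(Z;\mathbb C)$. They conjectured that it is rational when $\varphi$ has rational coefficients and $d>q+1$.

Known cases include certain singularities of complete intersection type [Su] and cases obtained from Nash residues [BS]. Recently Corrêa and Seade [CSe] treated smooth components of dimension $k-1$ with a local product structure and an invertible, semisimple, maximally resonant linear part.

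**Corollary 3.** *The Baum–Bott rationality conjecture holds for every $Z$ with $\dim Z\le k-2$.*

We make no claim about the conjecture when $\dim Z\ge k-1$.

### 1.2. Kupka components

Suppose $k\ge2$. A *Kupka component* of a foliation on $\mathbb P^n$ is a connected component $K$ of $\operatorname{Sing}\mathcal F$, of dimension $k-1$, at every point of which $d\omega\ne0$. Lins Neto asked whether the following holds for $q\ge 2$ [LN, Problem 1].

**Theorem B.** *Let $\mathcal F$ be a codimension $q$ foliation on $\mathbb P^n$, $n\ge q+2$, with a Kupka component $K$. Then $K$ is a transverse complete intersection $\{P_0=\dots=P_q=0\}$, and $\mathcal F$ is defined by*
$$\sum_{i=0}^q(-1)^i\deg(P_i)\,P_i\;dP_0\wedge\dots\wedge\widehat{dP_i}\wedge\dots\wedge dP_q .$$
*Thus $\mathcal F$ is given by the fibres of the rational map $[P_0:\dots:P_q]$ to a weighted projective space.*

The case $q=1$ is due to Cerveau–Lins Neto [CL1], Calvo-Andrade [CA1, CA2] and Brunella [Br]. For $q\ge2$, Calvo-Andrade, Corrêa and Fernández-Pérez [CCF] proved two kinds of special cases. In the first, the transversal type is linear with distinct eigenvalues and further hypotheses hold. In the second, the type is radial and $K$ is assumed to be a complete intersection.

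Theorem B needs none of these assumptions. By a theorem of Rosas [Rs], it also applies to every transversely product component of the singular set.

### 1.3. The method

Our argument resembles that of Cerveau [Ce] for foliations on $\mathbb P^3$ with simple singularities. He glues canonical local objects along a curve and prolongs the result by the Hironaka–Matsumura theorem [HM]. The local models then control the prolonged object along every divisor, because every divisor meets the curve.

Here the canonical object is the relation "$x$ and $y$ lie on the same plaque". We glue it along the diagonal, as in the algebraicity criteria of Bogomolov–McQuillan [BM] and Bost [Bo]. We prolong it from a shell by Rothstein's theorem, which takes the place of [HM]. Every divisor of the prolongation meets the shell, so nothing degenerates in codimension one. A purity lemma then produces the first integrals.

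## 2. Three classical tools

Analytic subsets are always closed.

**Gluing.** A section of a sheaf of sets over a closed subset of a metrizable space extends to a neighbourhood of that subset [Go, II.3.3]. We apply this to the sheaf of germs of analytic subsets.

**Prolongation.** Let $D\subset\mathbb C^m$ be a ball centred at $0$, let $0<a<b$, and put
$$B=\{z\in\mathbb C^{q+2}:|z|<b\},\qquad A=\{z\in B:|z|>a\}.$$

**Theorem R** (Rothstein; see [Ro], [Si]). *Let $V\subset D\times A$ be analytic of pure dimension $m+2$. After shrinking $D$ about $0$, there is an analytic set $\overline V\subset D\times B$ of pure dimension $m+2$ with $\overline V\cap(D\times A)=V$.*

The appendix proves exactly this statement. We also note:
$$\text{an analytic subset of }D\times B\text{ disjoint from }D\times A\text{ has dimension at most }m. \tag{1}$$
Indeed, its fibres over $D$ are compact analytic subsets of $B$, hence finite.

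**Purity.** The following is a form of Zariski's lemma on derivations (see [Li]).

**Lemma 4.** *Let $(G,g)$ be a normal analytic germ of dimension $d$. Let $\Phi:(G,g)\to(\mathbb C^d,0)$ be holomorphic, and a local biholomorphism outside an analytic subset of codimension at least two. Then $\Phi$ is an isomorphism of germs.*

*Proof.* Embed $G$ in some $\mathbb C^N$. Off the exceptional subset, the coordinate vector fields of $\mathbb C^d$ lift to $G$. By normality, their $N$ components extend to $G$, and then to the ambient germ. We obtain vector fields $X_1,\dots,X_d$ that preserve the ideal of $G$ and satisfy $X_i\Phi_j=\delta_{ij}$ on $G$.

Their flows preserve $G$. Hence
$$\Psi(s)=\exp(s_1X_1)\circ\dots\circ\exp(s_dX_d)(g)$$
maps $(\mathbb C^d,0)$ into $G$, and $\Phi\circ\Psi=\mathrm{id}$. So $\Psi$ embeds a smooth $d$-dimensional germ in the irreducible $d$-dimensional germ $G$. It is therefore an isomorphism. ∎

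## 3. Prolonging the graph of a foliation

Let $\mathcal F$ be a foliation of dimension $k\ge2$ on an open neighbourhood $W$ of $0\in\mathbb C^n$. Put $S=\operatorname{Sing}\mathcal F$ and $M=W\setminus S$.

At $p\in M$, two distinguished submersions differ by a local biholomorphism of $\mathbb C^q$. So the germ of $\{h(x)=h(y)\}$ at $(p,p)$ does not depend on $h$. By gluing, these germs define a closed submanifold $\Gamma_0$ of an open neighbourhood $\mathcal U$ of the diagonal in $M\times M$. After shrinking, $\mathcal U$ is a union of sets $N\times N$ such that
$$\Gamma_0\cap(N\times N)=\{h(x)=h(y)\}$$
for a distinguished submersion $h$ on $N$.

Thus $\dim\Gamma_0=n+k$. The projections $p_1,p_2:\Gamma_0\to M$ are submersions, and
$$(dp_1)^{-1}T\mathcal F=(dp_2)^{-1}T\mathcal F \tag{2}$$
as subbundles of $T\Gamma_0$.

Fix linear coordinates $x=(x',x'')\in\mathbb C^{k-2}\times\mathbb C^{q+2}$ and a number $\lambda\in\mathbb C$. On $\mathbb C^n\times\mathbb C^n$ use the linear coordinates
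$$w=(x',\,y-\lambda x)\in\mathbb C^m,\qquad z=x''\in\mathbb C^{q+2},\qquad m=n+k-2 .$$
The essential point is that $\dim\Gamma_0=m+2$. For $0<a<b$ and $\rho>0$ put
$$\Omega_\rho=\{|w|<\rho,\ |z|<b\},\qquad \Omega_\rho^+=\Omega_\rho\cap\{|z|>a\}.$$

**Proposition 5.** *Assume $\Omega_\rho\subset W\times W$. Let $\Gamma$ be a nonempty open subset of $\Gamma_0$ that is contained in $\Omega_\rho^+$ and closed there.*

1. *After decreasing $\rho$, there is an analytic set $\overline\Gamma\subset\Omega_\rho$ of pure dimension $n+k$ that coincides with $\Gamma$ in $\Omega_\rho^+$.*
2. *If $\overline\Gamma$ contains a point $(0,y_0)$ with $y_0\notin S$, then $\mathcal F$ has a defining form $df_1\wedge\dots\wedge df_q$ at $0$.*

*Proof.* Part 1 is Theorem R.

For part 2, let $\Sigma$ be the set of points $(x,y)\in\overline\Gamma$ at which at least one of the following holds:

- $x\in S$ or $y\in S$;
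- for $i=1$ or $2$, the kernel of $dp_i$ on the Zariski tangent space of $\overline\Gamma$ has dimension greater than $k$.

The second condition is a rank condition on a Jacobian matrix, so $\Sigma$ is analytic. That condition holds exactly where $\overline\Gamma$ is singular or some $p_i$ is not a submersion.

The set $\Sigma$ does not meet $\Omega_\rho^+$. By (1), it has codimension at least two in $\overline\Gamma$.

On the manifold $\overline\Gamma\setminus\Sigma$, both sides of (2) are holomorphic subbundles of corank $q$. By (1) again, every irreducible component of $\overline\Gamma$ meets $\Omega_\rho^+$. The identity theorem now shows that (2) holds on all of $\overline\Gamma\setminus\Sigma$.

Choose coordinates $(t,v)\in\mathbb C^q\times\mathbb C^k$ centred at $y_0$ in which $\mathcal F$ is given by $dt=0$. Near $(0,y_0)$ consider the map
$$\Phi:\overline\Gamma\to\mathbb C^n\times\mathbb C^k,\qquad \Phi(x,y)=(x,v(y)).$$
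Off $\Sigma$, a tangent vector killed by $dx$ is also killed by $dt$, by (2). If it is killed by $dv$ as well, it is zero. So $\Phi$ is a local biholomorphism off $\Sigma$.

Let $\nu:G\to\overline\Gamma$ be the normalization, and choose $g\in G$ above $(0,y_0)$. Since $\nu$ is finite, $\Sigma'=\nu^{-1}(\Sigma)$ has codimension at least two. By Lemma 4, $G$ is smooth at $g$, and $(x,v)$ are local coordinates there. Hence $t$ is a holomorphic function $\tau(x,v)$ on $(G,g)$.

Off $\Sigma'$, equation (2) reads
$$\ker d\tau=T_x\mathcal F\oplus\mathbb C^k .$$
Therefore $\partial\tau/\partial v=0$, so $\tau=f(x)$ for a germ $f:(\mathbb C^n,0)\to(\mathbb C^q,0)$. For $(x,v)\notin\Sigma'$, the differential $df_x$ has rank $q$ and kernel $T_x\mathcal F$. In particular $\operatorname{Crit}(f)\times(\mathbb C^k,0)\subset\Sigma'$, so $\operatorname{Crit}(f)$ has codimension at least two.

The forms $\omega$ and $df_1\wedge\dots\wedge df_q$ are thus proportional, and neither vanishes on a divisor. They differ by a unit. ∎

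## 4. Theorem A and Corollaries 1 and 2

**Proof of Theorem A.** We may assume $0\in S$, so that $k\ge2$. Choose $W$ so that $\dim S\le k-2$ throughout $W$. Choose generic linear coordinates and a small $b>0$, so that the closed ball $\{x'=0,\ |x''|\le b\}$ lies in $W$ and meets $S$ only at $0$. Take $a=b/2$ and $\lambda=1$.

The compact set $\{(x,x):x'=0,\ a\le|x''|\le b\}$ lies in $\mathcal U$. So for small $\rho$ we have $\Omega_\rho^+\subset\mathcal U$ and $\Omega_\rho\subset W\times W$. Apply Proposition 5 to $\Gamma=\Gamma_0\cap\Omega_\rho^+$.

The part of the diagonal in $\Omega_\rho$ is a connected manifold, and a nonempty open subset of it lies in $\Gamma$. It is therefore contained in $\overline\Gamma$, and $(0,0)\in\overline\Gamma$.

The set $\overline\Gamma\cap\{x=0\}$ is thus nonempty. It is cut out of $\overline\Gamma$ by $n$ equations, so it has dimension at least $k>\dim S$. Hence it contains a point $(0,y_0)$ with $y_0\notin S$. Proposition 5 gives $\omega=u\,df_1\wedge\dots\wedge df_q$.

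The last assertion is the degree zero case of the next lemma. ∎

**Lemma 6.** *With $\mathcal F$ and $f$ as above, let $\alpha$ be a germ of holomorphic form such that $i_X\alpha=i_Xd\alpha=0$ for all $X$ tangent to $\mathcal F$. Then $\alpha=f^*\beta$ for a germ of holomorphic form $\beta$ on $(\mathbb C^q,0)$.*

*Proof.* Choose representatives, and let $\Lambda$ be the connected component of $f^{-1}(0)$ containing $0$. It has dimension at least $k$, so it contains a point $y\notin S$. Near $y$ the map $f$ is a distinguished submersion. Hence $\alpha=f^*\beta$ near $y$, for a germ $\beta$ at $0\in\mathbb C^q$. Both sides are defined on a connected neighbourhood of $\Lambda$, so they also agree near $0$. ∎

**Proof of Corollary 1.** Let $Y$ be an irreducible component of $S$ with $\dim Y\le k-2$. Apply Theorem A at a point of $Y$ lying on no other component. Near that point, $Y$ is the locus where the $q\times n$ matrix $df$ has rank less than $q$. Such a locus has codimension at most $n-q+1$, so $\dim Y\ge q-1$.

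The radial example in §1.1 has singular set of dimension $k-1$. The foliation given by $(x_1,\dots,x_{q-1},\,x_q^2+\dots+x_n^2)$ has singular set of dimension $q-1$. So the bound is sharp. ∎

**Proof of Corollary 2.** We may assume $n>q+1$. Near a general point, $\omega=u\,dh_1\wedge\dots\wedge dh_q$ and $d\omega=du\wedge dh_1\wedge\dots\wedge dh_q$. So $d\omega$ defines a foliation of codimension $q+1$ whose tangent fields satisfy $i_X\omega=i_Xd\omega=0$. Apply Theorem A to this foliation, and Lemma 6 to $\alpha=\omega$. ∎

## 5. Rationality of Baum–Bott residues

We prove Corollary 3. Once Theorem A is available, the argument is a comparison of characteristic classes in the spirit of [Su] and [BS].

Let $\mathcal N$ be the quotient of the tangent sheaf by $T\mathcal F$. Let $U$ be a small neighbourhood of $Z$ that deformation retracts onto $Z$ and contains no other singular points.

**The residue.** We recall the definition from [BB]. A connection $\nabla$ on $\mathcal N|_{U\setminus Z}$ is *basic* if it has type $(1,0)$ and extends Bott's partial connection along $\mathcal F$. By Bott's vanishing theorem, its Chern forms satisfy $\varphi(c(\nabla))=0$ when $\deg\varphi>q$.

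Take a resolution $0\to E_r\to\dots\to E_0\to\mathcal N\to0$ by real-analytic complex vector bundles, after tensoring $\mathcal N$ with the real-analytic functions. Choose connections $D_i$ on the $E_i$ so that, outside a compact subset of $U$, the maps of the resolution commute with $D_r,\dots,D_0,\nabla$. Put
$$c(D)=\prod_i c(D_i)^{(-1)^i}.$$
Outside that compact set $c(D)=c(\nabla)$, so $\varphi(c(D))$ has compact support. Its class in $H_c^{2d}(U;\mathbb C)\cong H_{2n-2d}(Z;\mathbb C)$ is the residue. It is independent of all choices.

**A basic connection that extends across $Z$.** Assume $\dim Z\le k-2$. By Theorem A, $U$ is covered by open sets $U_\alpha$ carrying maps $f^\alpha$ as in that theorem.

Off $Z$, a $1$-form annihilating $T\mathcal F$ is a unique combination of the $df_i^\alpha$. The coefficients extend across $Z$ by Riemann's theorem. So the conormal sheaf is locally free on $U$, with frames $df^\alpha$. Its dual is a vector bundle $E$, and the natural map $\mathcal N\to E$ is an isomorphism off $Z$.

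Let $\nabla^\alpha$ be the flat connection on $E|_{U_\alpha}$ for which the frame dual to $df^\alpha$ is parallel. It is basic off $Z$. Patching by a partition of unity gives a connection $\nabla$ on all of $E$ that is basic off $Z$. By continuity,
$$\varphi(c(\nabla))=0\quad\text{on all of }U. \tag{3}$$
We compute the residue with this $\nabla$.

**Comparison.** Write
$$c(D)\,c(\nabla)^{-1}=1+\gamma_1+\gamma_2+\cdots .$$
The $\gamma_j$ are closed forms with compact support. They represent the Chern classes of the compactly supported K-theory class of the complex $E_r\to\dots\to E_0\to E$, which is exact off $Z$. In particular, their classes are integral.

To see this directly, note that these classes do not change under deformations of the connections that stay compatible outside a fixed compact set. Splitting the complex near infinity, we may assume that its even and odd parts are isomorphic there as bundles with connection. Add to both parts a bundle that makes the odd part trivial. Deform the connection on the odd part to the trivial one, making the same change on the even part near infinity. The $\gamma_j$ then become the Chern forms of a bundle that is trivial, together with its connection, outside a compact set.

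Now expand $\varphi$:
$$\varphi(c(D))=\varphi(c(\nabla))+\sum_{j\ge1}\gamma_j\wedge Q_j(c(\nabla),\gamma).$$
If $\varphi$ has rational coefficients, so do the polynomials $Q_j$. The first term vanishes by (3). Each remaining term is the product of an integral class with compact support and a rational class. Hence the residue is rational. ∎

## 6. Proof of Theorem B

Let $R$ be the radial vector field on $\mathbb C^{n+1}$. The foliation $\mathcal F$ is given by an integrable polynomial $q$-form $\omega$ with zero set of codimension at least two, such that $i_R\omega=0$ and $L_R\omega=c\,\omega$ for an integer $c>0$. Thus
$$i_Rd\omega=c\,\omega. \tag{4}$$

By (4), the zero set of $d\omega$ is contained in that of $\omega$. As in the proof of Corollary 2, $d\omega$ is therefore a defining form of a foliation $\mathcal G$ on $\mathbb C^{n+1}$. This foliation has codimension $q+1$ and dimension $k=n-q\ge2$, and it is invariant under homotheties.

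The singular set of $\mathcal G$ may be too large for Theorem A. We apply instead the construction of §3 to $\mathcal G$, with $a=1$, $b=2$ and $\lambda\ne1$. The twist by $\lambda$ will confine the graph to a neighbourhood of the cone over $K$.

**Step 1: the cone over $K$ is a leaf.** Let $\Lambda\subset\mathbb C^{n+1}\setminus\{0\}$ be the punctured cone over $K$. Choose an open neighbourhood $M_0$ of $\Lambda$ on which $d\omega\neq0$ and $\{\omega=0\}=\Lambda$.

Let $h$ be a distinguished submersion of $\mathcal G$ on a small open subset of $M_0$. Since the flow of $R$ preserves $\mathcal G$, we have $dh(R)=\xi\circ h$ for a vector field $\xi$ on the target. By (4),
$$\xi(h(x))=0\iff\omega(x)=0\iff x\in\Lambda .$$
So $\Lambda$ is locally a union of plaques. It is analytic of dimension $k$, so it is locally a single plaque. Thus $\Lambda$ is a manifold on which every $h$ is locally constant.

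**Step 2: a closed piece of the graph.** Let $\psi_t$ be the flow of $\xi$. For small real $t$ we have $h(e^tx)=\psi_t(h(x))$, and
$$\psi_t(p)-p=\Big(\int_0^tD\psi_s(p)\,ds\Big)\,\xi(p)=t\,(I+O(t))\,\xi(p),$$
locally uniformly in $p$. So for small $t\neq0$, the equality $h(e^tx)=h(x)$ holds exactly when $x\in\Lambda$.

Let $T\Subset M_0$ be an open neighbourhood of the compact set $\Lambda\cap\{x'=0,\ 1\le|x''|\le2\}$. By compactness of $\overline T$, we can fix $\lambda=e^t\neq1$ so close to $1$ that, for all $x\in\overline T$,
$$(x,\lambda x)\in\mathcal U,\qquad\text{and}\qquad (x,\lambda x)\in\Gamma_0\iff x\in\Lambda. \tag{5}$$

As $\rho\to0$, the closures of the $\Omega_\rho^+$ decrease to the compact set $\{(x,\lambda x):x'=0,\ 1\le|x''|\le2\}$. By (5), the points of this set with $x\in\overline T$ lie in $\mathcal U$. Those with $x\in\partial T$ lie in the open set $\mathcal U\setminus\Gamma_0$. The same two statements therefore hold for $\Omega_\rho^+$ when $\rho$ is small. Consequently
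$$\Gamma=\Gamma_0\cap\Omega_\rho^+\cap\{x\in T\}$$
is open in $\Gamma_0$ and closed in $\Omega_\rho^+$.

**Step 3: first integrals.** The cone $\overline\Lambda$ has dimension $k$, and $x'$ has $k-2$ components. So there is a unit vector $e\in\Lambda$ with $e'=0$. The segment
$$\sigma=\{(se,\lambda se):0<s<2\}$$
lies in $(\Lambda\times\Lambda)\cap\Omega_\rho$ for every $\rho$.

By (5), the point of $\sigma$ with $s=3/2$ lies in $\Gamma$. By Step 1, so does a neighbourhood of this point in $\Lambda\times\Lambda$. Let $\overline\Gamma$ be the prolongation given by Proposition 5. By the identity theorem, it contains the connected component of $(\Lambda\times\Lambda)\cap\Omega_\rho$ that contains $\sigma$.

Since $K$ is connected, so is $\Lambda_\varepsilon=\Lambda\cap\{|x|<\varepsilon\}$. For small $\varepsilon$, the set $\Lambda_\varepsilon\times\Lambda_\varepsilon$ lies in $\Omega_\rho$ and meets $\sigma$. So it lies in $\overline\Gamma$. Letting $x\to0$ gives $(0,y_0)\in\overline\Gamma$ for $y_0\in\Lambda_\varepsilon$, and such a $y_0$ is a regular point of $\mathcal G$.

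Proposition 5 now gives holomorphic germs $f_0,\dots,f_q$ and a unit $u$ at the origin with
$$df_0\wedge\dots\wedge df_q=u\,d\omega. \tag{6}$$

**Step 4: homogeneous first integrals.** We have $df_i\wedge d\omega=0$, and $d\omega$ is homogeneous. So every homogeneous component of $f_i$ is a first integral of $\mathcal G$.

The part of (6) of weight $c$ for $L_R$ is $u(0)\,d\omega\neq0$. Hence there are homogeneous components $P_i$ of $f_i$ with $\sum\deg P_i=c$ and $dP_0\wedge\dots\wedge dP_q\ne0$. This form is a holomorphic multiple of $d\omega$ of the same weight, so it is a constant multiple. After rescaling $P_0$,
$$d\omega=dP_0\wedge\dots\wedge dP_q .$$
Equation (4) now gives the formula in Theorem B.

Let $Y=\{P_0=\dots=P_q=0\}\subset\mathbb P^n$. The formula shows that $Y\subset\operatorname{Sing}\mathcal F$. It also shows that $K\subset Y$, because the $dP_i$ are independent along $\Lambda$.

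Finally, $Y$ is connected, since it is defined by $q+1\le n-1$ equations in $\mathbb P^n$. As $K$ is a connected component of $\operatorname{Sing}\mathcal F$, we get $K=Y$. The intersection is transverse because $d\omega\neq0$ along $\Lambda$. ∎

## Appendix. Proof of Theorem R

We follow the classical method of projecting and then pushing through level sets. A *variety* is an analytic set that is empty or of pure dimension $m+2$. We use the maximum principle in the following form.

**(MP)** A strictly plurisubharmonic function has no local maximum on an analytic set at a point where that set has positive dimension.

Fix $a'$ with $a<a'<b$. Choose $C>0$ so large that $\{C|w|^2\le b^2+2\}\subset D$, and put $\phi=|z|^2-C|w|^2$.

### Uniqueness

**(U1)** Let $O$ be an open subset of $D\times B$ containing $\{|z|>a'\}$, with all fibres over $D$ of the form $\{r(w)<|z|^2<b^2\}$, where $r(w)$ may be negative. Then two varieties in $O$ that agree on $\{|z|>a'\}$ are equal.

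Indeed, the nonempty fibres over $D$ of an irreducible component have positive dimension everywhere. If the component missed $\{|z|>a'\}$, then $|z|^2$ would attain a maximum on such a fibre, contrary to (MP).

**(U2)** A germ of variety at a point of $\{\phi=c\}$ is determined by its trace on $\{\phi>c\}$.

Indeed, apply (MP) to the fibre over $D$ through the point. It shows that each local irreducible component meets $\{\phi>c\}$ arbitrarily near that point.

### Local extension

*Let $\phi(p)=c$, and let $V$ be a variety in the intersection of $\{\phi>c\}$ with a neighbourhood of $p$. Then there is a variety near $p$ whose trace on $\{\phi>c\}$ is $V$.*

After a unitary change of $z$, we have $p=(w_0;r,0,\dots,0)$ with $r\ge0$. Put
$$s=(w-w_0,\,z_1-r)\in\mathbb C^{m+1},\qquad t=z_2,\qquad v=(z_3,\dots,z_{q+2}).$$
On $\{s=0\}$ we have $\phi=c+|t|^2+|v|^2$.

Replace $(s,t)$ by $(s,t)-Q(v)$, where $Q:\mathbb C^q\to\mathbb C^{m+2}$ is a homogeneous quadratic map. On a fixed small neighbourhood of $p$, and for all small $Q$, the following hold in the new coordinates:

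- (i) $\phi(0,t,v)\ge c+\frac12(|t|^2+|v|^2)$;
- (ii) $\phi$ is strictly plurisubharmonic in $(t,v)$ for each fixed $s$;
- (iii) $\phi(s_\varepsilon,t,v)>c$ for $s_\varepsilon=(0,\dots,0,\varepsilon)$ and all small $\varepsilon>0$.

Statement (iii) follows from (i), since $\phi(s_\varepsilon,t,v)-\phi(0,t,v)\ge\varepsilon^2-2\varepsilon|Q(v)|$.

For small $v\neq0$, the map $(Q,v)\mapsto(Q(v),v)$, written in the old coordinates, is a submersion into $\{\phi>c\}$. The preimage of $V$ has codimension $q$, so its dimension is at most that of the space of maps $Q$. For almost every $Q$, the set $V\cap\{s=t=0\}$ in the new coordinates is therefore countable. Fix such a $Q$, and a small $\delta>0$ such that the sphere $\{s=t=0,\ |v|=\delta\}$ misses $V$.

Choose $\tau>0$ small, then $\sigma>0$ small, and put
$$\Delta=\{|s|<\sigma,\ |t|<\tau\},\qquad \Pi=\Delta\times\{|v|<\delta\}.$$
We can arrange that the face $|v|=\delta$ of $\overline\Pi$ lies in $\{\phi>c\}\setminus V$. By (i), we can also arrange that the part $|t|\ge\tau/2$ of $\overline\Pi$ lies in $\{\phi>c\}$. By (iii), so does the part $s\in S_0$, for a small ball $S_0\subset\{|s|<\sigma\}$ centred at some $s_\varepsilon$.

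Hence $V\cap\Pi$ is proper, and so is a finite branched covering, over the Hartogs figure
$$H=\{(s,t)\in\Delta:\ |t|>\tau/2\ \text{ or }\ s\in S_0\}.$$
Let $v_1,\dots,v_\mu$ be its sheets, where $\mu=0$ is allowed. For each linear form $\ell$ on $\mathbb C^q$, the monic polynomial
$$P_\ell(s,t;X)=\prod_j\big(X-\ell(v_j(s,t))\big)$$
has coefficients holomorphic on $H$. By Hartogs' theorem, they extend to $\Delta$.

The equations $P_\ell(s,t;\ell(v))=0$, for all $\ell$, define an analytic subset of $\Delta\times\mathbb C^q$ that is finite over $\Delta$. Let $\widetilde V$ be the union of its components of dimension $m+2$. It equals $V\cap\Pi$ over $H$. The maximum principle for $|v|^2$ on the curves $\widetilde V\cap\{s=\text{const}\}$ shows that $\widetilde V\subset\Pi$.

It remains to compare $V\cap\Pi$ with $\widetilde V\cap\{\phi>c\}$. Let $Y$ be an irreducible component of either set, and suppose that $Y$ misses $\{|t|>\tau/2\}$. Pick $e\in Y$. The slice $Y\cap\{s=s(e)\}$ has positive dimension everywhere and does not accumulate on the face $|v|=\delta$. Its part where $\phi\ge\phi(e)$ is therefore compact. This contradicts (ii) and (MP).

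So every component of either set meets $\{|t|>\tau/2\}$, where the two sets agree. They are therefore equal.

### Global extension

Put $O_c=\{(w,z)\in D\times B:\phi>c\text{ or }|z|>a'\}$. Call $c$ *good* if there is a variety $V_c\subset O_c$ that agrees with $V$ on $\{|z|>a'\}$. The value $a'^2$ is good, and any value larger than a good one is good. By (U1), $V_c$ is unique and agrees with $V$ on $O_c\cap(D\times A)$.

Suppose that the infimum $c$ of the good values is at least $-1$. By uniqueness, $c$ is itself good. Consider the closed subset $F=\{\phi\ge c\}\cup\{|z|\ge a'\}$ of $D\times B$. Assign to each point of $F$ a germ of variety:

- the germ of $V_c$ at points of $O_c$;
- the germ of $V$ at points with $|z|>a$;
- the germ of the local extension of $V_c\cap\{\phi>c\}$ at points with $\phi=c$.

By (U2), these prescriptions are consistent and are locally induced by a single variety. By gluing, they define a variety in a neighbourhood of $F$. Since $\{\phi\ge-2,\ |z|\le a'\}$ is compact, this neighbourhood contains $O_{c'}$ for some $c'<c$. This contradicts the choice of $c$.

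Hence $-1$ is good. The set $O_{-1}$ contains $\{C|w|^2<1\}\times B$, so the restriction of $V_{-1}$ is the required extension. ∎
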